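# Confidence Intervals for Network Dependent Random Variables with Heterogeneous Means

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inference on the average mean of random variables that are weakly dependent along an observed sparse network, when the individual means are unrestricted. This is the situation in randomized experiments with interference. For independent data, Neyman's interval is valid under any heterogeneity and has the oracle length when there is none. We show that an interval with both properties exists if and only if the network has treewidth $o(n)$. The same condition characterizes the existence of a consistent HAC estimator with a positive semidefinite weight matrix. Length of order $n^{-1/2}$ is attainable if and only if the network has a balanced cut with $o(n)$ links. The impossibility results apply to all procedures, and they persist in Bernoulli experiments with bounded outcomes. When the covariances are known to lie in a convex set, we find the shortest attainable length. On random $d$-regular networks that allow dependence up to distance $r$, its value for i.i.d. normal data is $\cosh(\frac r4\log(d-1))$ times the oracle length.

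## 1. Introduction

This paper examines confidence intervals for the average of $n$ unknown means, each observed once with an error, when the errors are dependent along a network. The leading application is a randomized experiment with spillovers, where the means are the unit-level treatment effects. With independent errors, the answer goes back to Neyman (1923). Heterogeneity can only inflate the sample variance, so the usual interval is always valid, and it is asymptotically exact when the means are equal. We ask whether any procedure has these two properties under network dependence.

We obtain three main results.

1. Such a procedure exists exactly when deleting $o(n)$ links breaks the network into pieces of size $o(n)$.
2. If exactness is weakened to length $O_P(n^{-1/2})$, a procedure exists exactly when deleting $o(n)$ links splits the network into two parts of comparable size.
3. When the covariances lie in a known convex set, the shortest valid length is the value of a convex program, and a heteroskedasticity and autocorrelation consistent (HAC) type of estimator attains it.

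In the first two results, the positive half uses cluster-based intervals. Hence, wherever clustering cannot deliver these guarantees, no other method can.

Our framework is that of Kojevnikov, Marmer and Song (2021), henceforth KMS. Building on Doukhan and Louhichi (1999), they bound the covariance between Lipschitz functions of distant sets of nodes and weigh its decay against the growth of neighborhoods. Their HAC estimator assumes a common mean. We use their tradeoff to control quadratic forms with nonlocal weights in variables with arbitrary means. The lower bounds come from the other side of the same tradeoff. On an expander, a few steps of local averaging damp every direction except the constant one. Errors with a finite range of dependence can therefore have a very noisy average, and heterogeneous means can make the residuals look independent.

The question arises from the following line of work. Leung (2022) uses the central limit theorem of KMS for experiments with interference. The bias of his variance estimator is a quadratic form in the unit-level effects, which has no definite sign without further assumptions. The cause, visible in Example 4.1 of KMS, is that kernels of network distance need not be positive semidefinite. Kojevnikov (2021) builds positive semidefinite weights from overlaps of neighborhoods and proves consistency under additional conditions on the network. Gao and Ding (2025) restore conservativeness by taking the positive part of the weight matrix, which inflates the estimator. Aronow and Samii (2017) and Harshaw, Middleton and Sävje (2021) construct and optimize conservative quadratic bounds. To our knowledge, it has been open whether the extra conditions and the inflation can be avoided. We show that in general they cannot.

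Two impossibility results are closest to ours. Leung (2023) shows that clusters of low conductance are necessary and sufficient for the validity of cluster-robust methods. Our necessity statements cover every interval. Kojevnikov and Song (2023) consider large clusters whose internal dependence structure is unknown. They show that a large cluster prevents consistent variance estimation, and that a single large cluster prevents root-$n$ inference. Our two conditions parallel theirs, but in our lower bounds the network is known and dependence has finite range. We also borrow the use of cluster contrasts from Ibragimov and Müller (2010). Our testing and duality arguments are in the tradition of Donoho (1994) and Low (1997).

Section 2 gives the definitions and examples. Section 3 characterizes the networks that admit robust intervals, and Section 4 derives the optimal length. Proofs are in the Appendix.

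## 2. Networks, Heterogeneous Arrays, and Examples

### 2.1. Network Topology and Sparse Cuts

Let $G_n$ be a nonrandom undirected network on $N_n=\{1,\dots,n\}$, with path distance $d_n$. Write $N_n(i;s)=\{j:d_n(i,j)\le s\}$. The following assumption, and the function $D$ in it, are fixed throughout.

**Assumption 2.1.** For a nondecreasing unbounded function $D:\{0,1,\dots\}\to[1,\infty)$,
$$\frac1n\sum_{i\in N_n}|N_n(i;s)|^4\le D(s)\quad\text{for all } n,s.$$

Degrees may be unbounded, and neighborhoods may grow exponentially. A partition of $N_n$ *cuts* a link if the endpoints lie in different parts.

**Condition SC** (small clusters). There are partitions of $N_n$ that cut $o(n)$ links and whose largest part has size $o(n)$.

**Condition TC** (two clusters). There are $\gamma>0$ and sets $S_n$, with $\gamma n\le|S_n|\le(1-\gamma)n$ for large $n$, such that $\{S_n,S_n^c\}$ cuts $o(n)$ links.

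Merging parts shows that SC implies TC. The next fact is standard; see Böttcher et al. (2010) for related equivalences under bounded degree.

**Proposition 2.1.** *Condition SC holds if and only if $G_n$ has treewidth $o(n)$.*

*Proof.* The treewidth is at most the size of the largest part plus the number of endpoints of cut links. Conversely, a graph of treewidth $k$ has at most $k+1$ nodes whose removal leaves components of at most half its size (Robertson and Seymour, 1986). Apply this to all components larger than $\gamma n$, for $\lceil\log_2(1/\gamma)\rceil$ rounds. This removes $o(n)$ nodes. They meet $o(n)$ links, by Assumption 2.1 and the Cauchy–Schwarz inequality. Let $\gamma\to0$ slowly. ∎

### 2.2. Network Dependent Arrays

We observe $G_n$ and
$$Y_{n,i}=\mu_{n,i}+\varepsilon_{n,i},\qquad E\varepsilon_{n,i}=0,\qquad i\in N_n,$$
where the $\mu_{n,i}$ are nonrandom. Bars denote averages over $i$, and the target is $\bar\mu_n$. Let $\Sigma_n$ be the covariance matrix of $Y_n$, and put
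$$V_n=\operatorname{Var}(\sqrt n\,\bar Y_n)=n^{-1}\mathbf 1^\top\Sigma_n\mathbf 1 .$$
An array may be indexed by any infinite set of sample sizes, along which limits are then taken.

**Definition 2.1.** An array is *regular* if there are $C<\infty$, $p>4$, and a nonincreasing sequence $\theta_s\ge0$ with $\theta_0=1$ and
$$\sum_{s\ge0}D(3s)\,\theta_s^{1-4/p}<\infty,\tag{2.1}$$
such that the following hold for all $n$.

(a) $E|\varepsilon_{n,i}|^p\le C$ for all $i$.

(b) For all sets $S,S'$ at distance at least $s\ge1$, and all bounded functions $f,g$ that are Lipschitz for the $\ell^1$ distance,
$$|\operatorname{Cov}(f(\varepsilon_{n,S}),g(\varepsilon_{n,S'}))|\le C|S||S'|(\|f\|_\infty+\operatorname{Lip}f)(\|g\|_\infty+\operatorname{Lip}g)\,\theta_s .$$

(c) $V_n\ge1/C$.

The array is *homogeneous* if $\mu_{n,i}$ does not depend on $i$.

Part (b) is the $\psi$-dependence of KMS, and (2.1) is the tradeoff between decay and growth. We set $\theta_\infty=0$.

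Fix $\alpha\in(0,1)$ and let $z=\Phi^{-1}(1-\alpha/2)$. An *interval* $\mathcal I_n$ may depend on the data, the network, and independent randomization. Its length is $|\mathcal I_n|$.

**Definition 2.2.** An interval is *robust* if $\liminf_n P(\bar\mu_n\in\mathcal I_n)\ge1-\alpha$ for every regular array. It has the *oracle length* for an array if $|\mathcal I_n|=(1+o_P(1))\,2z\sqrt{V_n/n}$.

### 2.3. Examples

**2.3.1. Finite-range and Gaussian arrays.** An array has *finite range* if, for a fixed $r$, subvectors at distance greater than $r$ are independent. Then (b) and (2.1) hold with $\theta_s=1\{s\le r\}$.

For a Gaussian array, the covariance in (b) is at most $\operatorname{Lip}f\operatorname{Lip}g\sum_{i\in S,j\in S'}|\Sigma_{n,ij}|$ (Doukhan and Louhichi, 1999). Thus (a) and (b) hold whenever $|\Sigma_{n,ij}|\le B\theta_{d_n(i,j)}$ for a constant $B$.

**2.3.2. Experiments with interference.** Let $Z_1,\dots,Z_n$ be independent Bernoulli$(q)$ assignments, with $q\in(0,1)$ fixed. Unit $i$ has a nonrandom outcome function $y_i:\{0,1\}^n\to[0,1]$, and we observe $Z$ and $(y_i(Z))_i$. The Horvitz–Thompson summands
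$$Y_{n,i}=\Big(\frac{Z_i}{q}-\frac{1-Z_i}{1-q}\Big)y_i(Z)\tag{2.2}$$
have means
$$\tau_{n,i}=E[y_i(Z)\mid Z_i=1]-E[y_i(Z)\mid Z_i=0].$$
Their average $\bar\tau_n$ is the estimand of Sävje, Aronow and Hudgens (2021). We call the experiment *regular* if (2.2) is a regular array. Leung (2022) shows that (b) holds when the influence of distant assignments decays.

**2.3.3. Networks.** Boxes in a lattice satisfy SC. Expanders of bounded degree, such as random $d$-regular graphs with $d\ge3$, violate both conditions. An Erdős–Rényi graph with fixed mean degree above one lies in between. With high probability it has a positive fraction of isolated nodes, which gives a balanced cut, and its treewidth is linear (Lee, Lee and Oum, 2012).

## 3. Existence of Robust Confidence Intervals

### 3.1. Limit Theorems

The first result specializes the central limit theorem of KMS.

**Proposition 3.1.** *For every regular array, $\sqrt{n/V_n}\,(\bar Y_n-\bar\mu_n)\to_d\mathcal N(0,1)$.*

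For a nonrandom symmetric matrix $K$, define
$$\hat V_n(K)=n^{-1}(Y_n-\bar Y_n\mathbf 1)^\top K(Y_n-\bar Y_n\mathbf 1).$$
We write $K\succeq0$ if $K$ is positive semidefinite, and $\|K\|_F$ for its Frobenius norm. Some statements use the uniform growth bound
$$\max_{i\in N_n}|N_n(i;s)|^2\le D(s)\quad\text{for all }n,s.\tag{3.1}$$

**Proposition 3.2.** *Let $K_n\succeq0$ and $\|K_n\|_F=o(n)$. Suppose that either $|K_{n,ij}|\le1$ for all $i,j$, or (3.1) holds. Then for every regular array,*
$$\hat V_n(K_n)\ge n^{-1}\operatorname{tr}(K_n\Sigma_n)-o_P(1).$$
*If the array is homogeneous, then $\hat V_n(K_n)=n^{-1}\operatorname{tr}(K_n\Sigma_n)+o_P(1)$.*

The weights need not be related to the network distance, and the means need not be bounded.

### 3.2. Intervals of Oracle Length

**Theorem 3.1.** *The following are equivalent.*

*(a) Condition SC holds.*

*(b) Some robust interval has the oracle length for every homogeneous regular array.*

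*(c) For some robust interval and some $L<\infty$, $P(\sqrt n|\mathcal I_n|\le L)\to1$ when $Y_n\sim\mathcal N(0,I)$.*

*(d) There are nonrandom $K_n\succeq0$ such that $\hat V_n(K_n)-V_n\to_P0$ for every homogeneous regular array.*

The proof shows that the failure is severe. If SC does not hold, every interval obeying the length bound in (c) has arbitrarily small limiting coverage for some Gaussian array of finite range. This includes the Wald interval built from any variance estimator that is consistent for i.i.d. data.

Part (d) settles when an analogue of the Newey and West (1987) estimator exists. It also covers multiplier bootstraps. If the multipliers $w_i$ are independent of the data, the bootstrap variance of $n^{-1/2}\sum_iw_i(Y_{n,i}-\bar Y_n)$ is $\hat V_n(K)$ with $K=\operatorname{Cov}(w)\succeq0$.

### 3.3. Intervals of Root-$n$ Length

**Theorem 3.2.** *A robust interval with $|\mathcal I_n|=O_P(n^{-1/2})$ for every homogeneous regular array exists if and only if Condition TC holds. If TC fails, then for every robust interval there is a real sequence $a_n$ such that $\sqrt n|\mathcal I_n|$ is not $O_P(1)$ when $Y_n\sim\mathcal N(a_n\mathbf 1,I)$.*

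On an expander, robustness to heterogeneity therefore costs the parametric rate, even when the data happen to be i.i.d.

### 3.4. Randomized Experiments

In an experiment, all randomness comes from an observed assignment with a known law. This additional information does not change the answers.

Call an interval based on $Z$ and the outcomes *design-robust* if it covers $\bar\tau_n$ with probability at least $1-\alpha-o(1)$ in every regular experiment. As a benchmark without interference, let $P_{n,a}$ be the law of the data when
$$y_i(Z)=\Phi\big(U_i+a(2Z_i-1)\big),$$
where the $U_i$ are i.i.d. standard normal and independent of $Z$.

**Theorem 3.3.** *(a) Each of the following is equivalent to Condition SC:*

- *Some design-robust interval has the oracle length in every regular experiment with $\tau_{n,1}=\dots=\tau_{n,n}$.*
- *Some design-robust interval satisfies $P_{n,0}(\sqrt n|\mathcal I_n|\le L)\to1$ for a constant $L$.*

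*(b) A design-robust interval with $|\mathcal I_n|=O_P(n^{-1/2})$ under $P_{n,a_n}$, for every real sequence $a_n$, exists if and only if Condition TC holds.*

## 4. Optimal Robust HAC Estimation

### 4.1. The Efficiency Bound

Section 3 assumes no knowledge of the constants in Definition 2.1. We now suppose that $\Sigma_n$ is known to lie in a set $\mathcal S_n$, and we measure length at a benchmark covariance $\Sigma_n^0$.

**Assumption 4.1.** (i) The bound (3.1) holds. (ii) $\mathcal S_n$ is a compact convex set of covariance matrices satisfying $|\Sigma_{ij}|\le B\theta_{d_n(i,j)}$, for a constant $B$ and a sequence $\theta$ as in Definition 2.1. (iii) $\Sigma_n^0\in\mathcal S_n$, and its eigenvalues are bounded away from zero.

An interval is *$\mathcal S$-robust* if the coverage requirement holds for all regular arrays with $\Sigma_n\in\mathcal S_n$. Let $M_+$ denote the spectral positive part of a symmetric matrix $M$, and define
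$$V^*=\lim_{R\to\infty}\limsup_{n\to\infty}\ \max\Big\{n^{-1}\mathbf 1^\top\Sigma\mathbf 1:\ \Sigma\in\mathcal S_n,\ \|(\Sigma-\Sigma_n^0)_+\|_F\le R\Big\}.\tag{4.1}$$

**Theorem 4.1.** *Let Assumption 4.1 hold.*

*(a) If an $\mathcal S$-robust interval satisfies $P(|\mathcal I_n|\le2z\sqrt{v/n})\to1$ when $Y_n\sim\mathcal N(0,\Sigma_n^0)$, then $v\ge V^*$.*

*(b) There is an $\mathcal S$-robust interval such that $P(|\mathcal I_n|\le2z\sqrt{v/n})\to1$ for every $v>V^*$ and every homogeneous regular array with covariance $\Sigma_n^0$.*

The interval in (b) is centered at $\bar Y_n$. Its variance estimator is $\hat V_n(K_n)$ plus a nonrandom correction, where $K_n$ solves a convex program that depends on $\mathcal S_n$ and $\Sigma_n^0$. Taking the smallest of finitely many such estimators attains the bound at finitely many benchmarks at once.

### 4.2. Regular Networks

Fix $d\ge3$ and put $\rho=2\sqrt{d-1}$. Suppose that $G_n$ is $d$-regular, with adjacency matrix $A_n$, and that:

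- for each $s$, the $s$-neighborhoods of all but $o(n)$ nodes are trees;
- the eigenvalues of $A_n$ on $\mathbf 1^\perp$ are at most $\rho+o(1)$ in absolute value.

Random $d$-regular graphs have these properties with high probability (McKay, 1981; Friedman, 2008). Take $D(s)=(d+1)^{4s}$.

**Theorem 4.2.** *For such networks, let $\mathcal S_n$ consist of the covariance matrices with $\Sigma_{ii}\le B$ and with $\Sigma_{ij}=0$ when $d_n(i,j)>r$, where $B\ge2$ and $r\ge1$ are fixed. For $\Sigma_n^0=I$,*
$$\sqrt{V^*}=\cosh\Big(\frac r4\log(d-1)\Big).$$

For $d=10$, the best robust interval is $5/3$ times the oracle length when $r=2$, and $41/9$ times when $r=4$.

## References

Aronow, P. M., Samii, C., 2017. Estimating average causal effects under general interference, with application to a social network experiment. Annals of Applied Statistics 11.

Böttcher, J., Pruessmann, K. P., Taraz, A., Würfl, A., 2010. Bandwidth, expansion, treewidth, separators and universality for bounded-degree graphs. European Journal of Combinatorics 31.

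Donoho, D. L., 1994. Statistical estimation and optimal recovery. Annals of Statistics 22.

Doukhan, P., Louhichi, S., 1999. A new weak dependence condition and applications to moment inequalities. Stochastic Processes and their Applications 84.

Friedman, J., 2008. A proof of Alon's second eigenvalue conjecture and related problems. Memoirs of the AMS 195.

Gao, M., Ding, P., 2025. Causal inference in network experiments: regression-based analysis and design-based properties. arXiv:2309.07476.

Harshaw, C., Middleton, J. A., Sävje, F., 2021. Optimized variance estimation under interference and complex experimental designs. arXiv:2112.01709.

Ibragimov, R., Müller, U. K., 2010. t-statistic based correlation and heterogeneity robust inference. Journal of Business & Economic Statistics 28.

Kojevnikov, D., 2021. The bootstrap for network dependent processes. arXiv:2101.12312.

Kojevnikov, D., Marmer, V., Song, K., 2021. Limit theorems for network dependent random variables. Journal of Econometrics 222. arXiv:1903.01059.

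Kojevnikov, D., Song, K., 2023. Some impossibility results for inference with cluster dependence with large clusters. Journal of Econometrics 237.

Krivelevich, M., 2018. Finding and using expanders in locally sparse graphs. SIAM Journal on Discrete Mathematics 32.

Lee, C., Lee, J., Oum, S., 2012. Rank-width of random graphs. Journal of Graph Theory 70.

Leung, M. P., 2022. Causal inference under approximate neighborhood interference. Econometrica 90.

Leung, M. P., 2023. Network cluster-robust inference. Econometrica 91.

Low, M. G., 1997. On nonparametric confidence intervals. Annals of Statistics 25.

McKay, B. D., 1981. The expected eigenvalue distribution of a large regular graph. Linear Algebra and its Applications 40.

Mohar, B., 1989. Isoperimetric numbers of graphs. Journal of Combinatorial Theory B 47.

Newey, W. K., West, K. D., 1987. A simple, positive semi-definite, heteroskedasticity and autocorrelation consistent covariance matrix. Econometrica 55.

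Neyman, J., 1923. On the application of probability theory to agricultural experiments. Translated in Statistical Science 5 (1990).

Robertson, N., Seymour, P. D., 1986. Graph minors. II. Algorithmic aspects of tree-width. Journal of Algorithms 7.

Sävje, F., Aronow, P. M., Hudgens, M. G., 2021. Average treatment effects in the presence of unknown interference. Annals of Statistics 49.

## Appendix A

We drop the subscript $n$ when possible. The constant $C$ does not depend on $n$ and may change from line to line.

### A.1. Auxiliary Results

The first lemma uses the censoring and counting arguments of KMS. Let $v_i=\sum_j|\Sigma_{ij}|$, and let $c_{ijkl}$ be the joint cumulant of $\varepsilon_i,\varepsilon_j,\varepsilon_k,\varepsilon_l$.

**Lemma A.1.** *For a regular array:*

*(a) $\sum_iv_i^2\le Cn$ and $\sum_{i,j,k,l}|c_{ijkl}|\le Cn$. In particular, $V_n\le C$.*

*(b) Under (3.1), $\max_iv_i\le C$ and $\max_{i,j}\sum_{k,l}|c_{ijkl}|\le C$.*

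*(c) For partitions that cut $o(n)$ links, the sum of $|\Sigma_{ij}|$ over $i,j$ in different parts is $o(n)$.*

*Proof.* Put $t_s=\theta_s^{1-4/p}$. Let $\xi,\xi'$ be monomials in the errors, of total degree at most four, whose index sets are at distance at least $s\ge1$. Censor each error to $[-b,b]$, where $b\ge1$. The censored monomials have covariance at most $Cb^4\theta_s$ in absolute value. Censoring matters only on an event of probability at most $Cb^{-p}$, so by Hölder's inequality it changes the covariance by at most $Cb^{4-p}$. Taking $b=\theta_s^{-1/p}$, or $b\to\infty$ if $\theta_s=0$, gives
$$|\operatorname{Cov}(\xi,\xi')|\le Ct_s.\tag{A.1}$$
Hence $v_i\le C\sum_s|N(i;s)|t_s$. The bounds on $v_i$ follow from Minkowski's inequality and (2.1).

For a quadruple $(i,j,k,l)$, let $s$ be the largest distance between two nonempty groups into which its four entries can be split. The cumulant is a sum of at most four covariances across such a split, each multiplied by a bounded factor. Thus $|c_{ijkl}|\le Ct_s$, and it vanishes if $s=\infty$. By maximality of $s$, joining entries at distance at most $s$ gives a connected graph on the four entries. So $j,k,l\in N(i;3s)$, and
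$$\sum_{j,k,l}|c_{ijkl}|\le C\sum_s|N(i;3s)|^3t_s,\qquad \sum_{k,l}|c_{ijkl}|\le C\sum_s|N(i;3s)|^2t_s .$$
This completes (a) and (b).

For (c), let $\partial$ be the set of endpoints of cut links. Two nodes in different parts at distance at most $r$ both lie in $N(w;r)$ for some $w\in\partial$. The number of such pairs is at most
$$\sum_{w\in\partial}|N(w;r)|^2\le\big(|\partial|\,nD(r)\big)^{1/2}=o(n).$$
By (A.1), pairs at distance greater than $r$ contribute at most $Cn\sum_{s>r}D(s)t_s$. Let $n\to\infty$ and then $r\to\infty$. ∎

A *$(\Delta,\lambda)$-expander* is a graph with degrees at most $\Delta$ whose Laplacian has second smallest eigenvalue at least $\lambda>0$. The following extraction argument is standard; compare Krivelevich (2018).

**Lemma A.2.** *(a) If SC fails, there are $\gamma,\Delta,\lambda>0$ such that infinitely many $G_n$ have a subgraph that is a $(\Delta,\lambda)$-expander with more than $\gamma n$ nodes.*

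*(b) If TC fails, then for every $\gamma\in(0,1/3)$ there are $\Delta,\lambda>0$ such that infinitely many $G_n$ have such a subgraph with more than $(1-\gamma)n$ nodes.*

*Proof.* Fix $\gamma,\eta\in(0,1)$. First delete all links at nodes of degree above $\Delta$. There are at most $nD(1)/\Delta^3$ of them, which is at most $\eta n/2$ for large $\Delta$.

Put $h=\eta/(2+2\log_2(1/\gamma))$. Suppose that a component with more than $\gamma n$ nodes has a subset $S$, containing at most half of its nodes, that is joined to the rest by fewer than $h|S|$ links. Delete these links, charge $h$ to each node of $S$, and repeat while possible. Each charge at least halves the component of the charged node. So a node is charged at most $1+\log_2(1/\gamma)$ times, and at most $\eta n$ links are deleted in all.

Every remaining component with more than $\gamma n$ nodes has edge expansion at least $h$. By Cheeger's inequality (Mohar, 1989), it is a $(\Delta,h^2/(2\Delta))$-expander.

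If SC fails, then for some $\gamma$ and infinitely many $n$, deleting at most $\gamma n$ links always leaves a component larger than $\gamma n$. Taking $\eta=\gamma$ proves (a).

If TC fails, then for each $\gamma$ there is $\eta>0$ such that, for infinitely many $n$, every set of size in $[\gamma n,(1-\gamma)n]$ has more than $\eta n$ boundary links. No union of the remaining components can then have size in this range. Since $\gamma<1/3$, one component has more than $(1-\gamma)n$ nodes. ∎

**Lemma A.3.** *Let $P_n=\mathcal N(0,\Sigma_n^0)$ and $Q_n=\mathcal N(0,\Sigma_n^0+E_n)$, where $\Sigma_n^0\succeq cI$ for some $c>0$, $E_n\succeq0$, and $\|E_n\|_F=O(1)$. If events $B_n$ satisfy $P_n(B_n)\to0$, then $Q_n(B_n)\to0$. The events may involve independent randomization.*

*Proof.* Let $\lambda_k\ge0$ be the eigenvalues of $(\Sigma^0)^{-1/2}E(\Sigma^0)^{-1/2}$. Then
$$\mathrm{KL}(Q_n\|P_n)=\tfrac12\sum_k\big(\lambda_k-\log(1+\lambda_k)\big)\le\|E\|_F^2/(4c^2).$$
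Data processing gives $Q_n(B_n)\log(1/P_n(B_n))\le\mathrm{KL}(Q_n\|P_n)+\log2$. ∎

The next lemma is the main step in the lower bounds of Section 3. In an experiment with outcomes in $(0,1)$, the data are equivalent to $(Z,X)$, where
$$X_i=(2Z_i-1)\Phi^{-1}(y_i(Z)).\tag{A.2}$$
When we evaluate an experimental interval under a Gaussian law, we mean that $X$ has this law and is independent of $Z$. In this sense $P_{n,a}$ is $\mathcal N(a\mathbf 1,I)$.

**Lemma A.4.** *Given $L\ge2$, $\gamma\in(0,1)$ and $\eta\in(0,1/8)$, there is $\kappa\ge1$, depending only on $L,\gamma,\eta,q$, with the following property.*

*Suppose that, along a subsequence, $G_n$ has a subgraph $H_n$ that is a $(\Delta,\lambda)$-expander with $m\ge\gamma n$ nodes, where $\Delta,\lambda$ are fixed. Put*
$$u=m^{-1/2}\mathbf 1_{H_n},\qquad Q_n=\mathcal N(0,I+2\kappa uu^\top).$$
*Suppose also that $\limsup_n Q_n(\sqrt n|\mathcal I_n|>L)\le2\eta$ along this subsequence.*

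*(a) If $\mathcal I_n$ is an interval for $\bar\mu_n$, there is a regular Gaussian array of finite range with $\limsup_n P(\bar\mu_n\in\mathcal I_n)\le3\eta$.*

*(b) If $\mathcal I_n$ is an interval for $\bar\tau_n$, there is a regular experiment of finite range with $\limsup_n P(\bar\tau_n\in\mathcal I_n)\le3\eta$.*

*Proof.* Let $\Lambda$ be the Laplacian of $H_n$. The matrix $W=I-\Lambda/(2\Delta)$ is symmetric and stochastic, and its nontrivial eigenvalues lie in $[0,1-\lambda/(2\Delta)]$. Given $\kappa$, choose $r$ with $\kappa(1-\lambda/(2\Delta))^{2r}\le1$. Let $M=\sqrt\kappa\,W^r$, extended by zeros outside $H_n$, and let $\Sigma=M^2$.

The entries of $M$ are nonnegative and vanish beyond distance $r$. Its rows in $H_n$ sum to $\sqrt\kappa$. Moreover,
$$\Sigma u=\kappa u,\qquad\Sigma\preceq I+\kappa uu^\top,\qquad\mathbf 1^\top\Sigma\mathbf 1=\kappa m.\tag{A.3}$$
Put $\Omega=I+2\kappa uu^\top$. Then $\Omega-\Sigma\succeq0$, and we draw $\mu\sim\mathcal N(0,\Omega-\Sigma)$.

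(a) Let $Y=\mu+\varepsilon$, with $\varepsilon\sim\mathcal N(0,\Sigma)$ independent of $\mu$. Then $Y\sim Q_n$ and $\operatorname{Cov}(Y,\sqrt n\,\bar\varepsilon)=\kappa\sqrt{m/n}\,u$. Given $Y$, the variable $\sqrt n\,\bar\mu=\sqrt n(\bar Y-\bar\varepsilon)$ is therefore normal with variance
$$\frac mn\Big(\kappa-\frac{\kappa^2}{1+2\kappa}\Big)\ge\frac{\gamma\kappa}2 .$$
It follows that
$$P(\bar\mu\in\mathcal I_n)\le L/\sqrt{\gamma\kappa}+Q_n(\sqrt n|\mathcal I_n|>L).$$
Take $\kappa\ge L^2/(\gamma\eta^2)$. For each $n$, fix a value of $\mu$ whose coverage is at most this average. The resulting array is Gaussian, regular, and of finite range.

(b) Let $\xi_j(b)$, for $j\in N_n$ and $b\in\{0,1\}$, be i.i.d. standard normal, with $\xi,\mu,Z$ independent. For an assignment $w\in\{0,1\}^n$, define
$$X_i(w)=\mu_i+\sum_jM_{ij}\xi_j(w_j),\qquad y_i(w)=\Phi\big((2w_i-1)X_i(w)\big).$$
For fixed $(\mu,\xi)$, this is an experiment in which $y_i$ depends only on the assignments within distance $r$ of $i$. Averaged over $(\mu,\xi)$, the vector (A.2) equals $X(Z)$, has law $Q_n$, and is independent of $Z$. Let $E'$ and $P'$ refer to an independent copy $Z'$ of $Z$. Then
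$$\bar\tau=\frac1n\sum_i\Big(E'[\Phi(X_i(Z'))\mid Z_i'=1]+E'[\Phi(X_i(Z'))\mid Z_i'=0]-1\Big).\tag{A.4}$$

Let $\xi^*=(\xi_j(1-Z_j))_j$ be the vector of unused entries, and put $\zeta=u^\top\xi^*$. Let $\mathcal F$ be generated by $Z$, $\mu$, $(\xi_j(Z_j))_j$, $\xi^*-\zeta u$, and any randomization. The interval is $\mathcal F$-measurable, while $\zeta$ is standard normal and independent of $\mathcal F$. We can write
$$X_i(w)=X_i^0(w)+\zeta m^{-1/2}R_i(w),\qquad R_i(w)=\sum_jM_{ij}1\{w_j\ne Z_j\},$$
where $X_i^0(w)$ is $\mathcal F$-measurable. Given $Z$, it is centered normal with variance at most $\Omega_{ii}$, which is at most $2$ for large $n$. With $q_*=\min(q,1-q)$, we have $0\le R_i\le\sqrt\kappa$, and $E'R_i(Z')\ge q_*\sqrt\kappa$ for $i\in H_n$.

Fix $t>0$ and put
$$F=m^{-1}\sum_{i\in H_n}P'(|X_i^0(Z')|>t).$$
Then $EF\le2/t^2$, so $P(F>q_*/2)\le4/(q_*t^2)$. Differentiate (A.4) in $\zeta$, holding $\mathcal F$ fixed. For a nonnegative variable, the sum of the two conditional expectations is at least the unconditional expectation. Also $|X_i-X_i^0|\le1$ for $|\zeta|\le t$ and large $n$. Hence, on $\{F\le q_*/2\}$ and for $|\zeta|\le t$,
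$$\sqrt n\,\frac{\partial\bar\tau}{\partial\zeta}\ \ge\ \Phi'(t+1)\sqrt{\kappa m/n}\,(q_*-F)\ \ge\ \tfrac12\Phi'(t+1)\,q_*\sqrt{\gamma\kappa}.$$
So an $\mathcal F$-measurable interval both contains $\bar\tau$ and has length at most $L/\sqrt n$ with probability at most
$$\frac4{q_*t^2}+\frac1{t^2}+\frac{2L}{\Phi'(t+1)\,q_*\sqrt{\gamma\kappa}}.$$
Choose $t$ and then $\kappa$ so that this is at most $\eta/2$.

Apply this bound to $\mathcal I_n$ and to $[\bar Y-n^{-1/2},\bar Y+n^{-1/2}]$, with $Y$ as in (2.2). The event
$$\{\bar\tau\in\mathcal I_n\}\cup\{\sqrt n|\bar Y-\bar\tau|\le1\}$$
then has probability at most $3\eta+o(1)$. For each $n$, fix $(\mu,\xi)$ for which its conditional probability is no larger. In this experiment, $\sqrt n|\bar Y-\bar\tau|>1$ with probability at least $1/2$ for large $n$, so $V_n\ge1/2$. The summands are bounded and have range $2r$. The experiment is therefore regular. ∎

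### A.2. Proofs of the Main Results

**Proof of Proposition 3.1.** We use Theorem 3.2 of KMS, bounding their network statistic by taking the Hölder exponent in its definition equal to two. In this form, it gives asymptotic normality under (a)–(c) of Definition 2.1, provided that some $m_n\to\infty$ satisfies $n^{3/2}\theta_{m_n}^{1-1/p}\to0$ and, for $k=1,2$,
$$n^{-k/2}\Big(\frac1n\sum_i|N(i;m_n)|^{2k}\Big)^{1/2}\sum_{s\ge0}\Big(\frac1n\sum_i|N(i;s)|^2\Big)^{1/2}\theta_s^{1-(k+2)/p}\to0 .$$
An array indexed by a subsequence can be completed with i.i.d. rows.

Let $m_n$ be the largest $m$ with $D(m)\le n^{3/2}$. By (2.1), the displayed quantity is at most $Cn^{-k/2}n^{3k/8}$, which tends to zero. For large $n$, also $n^{3/2}\theta_{m_n}^{1-1/p}\le D(3m_n)\theta_{m_n}^{1-4/p}\to0$. ∎

**Proof of Proposition 3.2.** We have
$$\operatorname{Var}(\varepsilon^\top K\varepsilon)=2\operatorname{tr}\big((K\Sigma)^2\big)+\sum_{i,j,k,l}K_{ij}K_{kl}c_{ijkl}.$$
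If $|K_{ij}|\le1$, Lemma A.1(a) bounds the last sum by $Cn$, and
$$\operatorname{tr}\big((K\Sigma)^2\big)\le\sum_{i,j}|K_{ij}|v_iv_j\le\|K\|_F\sum_iv_i^2=o(n^2).$$
Under (3.1), both terms are at most $C\|K\|_F^2=o(n^2)$. This follows from Lemma A.1(b), from $\|\Sigma\|\le\max_iv_i$, and from $2|K_{ij}K_{kl}|\le K_{ij}^2+K_{kl}^2$. In either case,
$$\varepsilon^\top K\varepsilon=\operatorname{tr}(K\Sigma)+o_P(n).\tag{A.5}$$
Write $\|x\|_K^2=x^\top Kx$. For nonrandom $x$,
$$\operatorname{Var}(x^\top K\varepsilon)\le\|x\|_K^2\,\big(\operatorname{tr}((K\Sigma)^2)\big)^{1/2}=o(n)\|x\|_K^2.\tag{A.6}$$

Now $Y-\bar Y\mathbf 1=\varepsilon+x$, where $x=(\mu-\bar\mu\mathbf 1)-\bar\varepsilon\mathbf 1$. We have $\|\bar\varepsilon\mathbf 1\|_K^2\le n\bar\varepsilon^2\|K\|_F=o_P(n)$. Applying (A.6) to $\mu-\bar\mu\mathbf 1$ and to $\mathbf 1$ gives
$$|x^\top K\varepsilon|\le\big(\|x\|_K+o_P(\sqrt n)\big)\,o_P(\sqrt n).$$
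Completing the square shows that $\|x\|_K^2+2x^\top K\varepsilon\ge-o_P(n)$. For a homogeneous array $x=-\bar\varepsilon\mathbf 1$, and both terms are $o_P(n)$. Combining this with (A.5) proves the two claims. ∎

**Proof of Theorem 3.1.** *(a) implies (b) and (d).* Let $K_{ij}=1$ if $i$ and $j$ lie in the same part, and $K_{ij}=0$ otherwise. Then $K\succeq0$, and $\|K\|_F^2$ is at most $n$ times the size of the largest part. Lemma A.1(c) gives $n^{-1}\operatorname{tr}(K\Sigma)=V_n+o(1)$. By Proposition 3.2, $\hat V_n(K)\ge V_n-o_P(1)$, with $\hat V_n(K)=V_n+o_P(1)$ for homogeneous arrays. This proves (d). By Proposition 3.1, the interval $\bar Y\pm z(\hat V_n(K)/n)^{1/2}$ satisfies (b).

*(b) implies (c).* Take any $L>2z$.

*(c) implies (a).* Suppose that SC fails. Take the expanders of Lemma A.2(a), assume $L\ge2$ without loss of generality, and fix $\eta\in(0,1/8)$. Let $\kappa$ and $Q_n$ be as in Lemma A.4. By Lemma A.3, $Q_n(\sqrt n|\mathcal I_n|>L)\to0$. Lemma A.4(a) gives a regular array with limiting coverage at most $3\eta$. For small $\eta$, this contradicts robustness.

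*(d) implies (a).* Let $\tilde K=\Pi K\Pi$, where $\Pi$ projects onto $\mathbf 1^\perp$. Under $\mathcal N(0,I)$, the estimator $\hat V=n^{-1}Y^\top\tilde KY$ is a nonnegative combination of $\chi_1^2$ variables. Hence $\|\hat V\|_4\le C\,E\hat V$. Since $\hat V\to_P1$, the Paley–Zygmund inequality shows that $E\hat V$ is bounded. Thus $\hat V\to1$ in $L^2$, which means that $\operatorname{tr}\tilde K=n+o(n)$ and $\|\tilde K\|_F=o(n)$.

If SC fails, construct $\Sigma$ as in (A.3) from the expanders of Lemma A.2(a), with $\kappa=3/\gamma$. The array $\mathcal N(0,\Sigma)$ is homogeneous and regular, and $V_n\ge3$. For this array,
$$E\hat V\le n^{-1}\big(\operatorname{tr}\tilde K+\kappa\|\tilde K\|_F\big)\to1.$$
As $\hat V\ge0$, it cannot be consistent. ∎

**Proof of Theorem 3.2.** Suppose that TC holds. Let $\bar Y'$ and $\bar Y''$ be the sample means over $S_n$ and $S_n^c$. Put $T=\bar Y'-\bar Y''$ and $\sigma_n^2=n\operatorname{Var}T$. By Lemma A.1, $\sigma_n=O(1)$ and $n\operatorname{Cov}(\bar Y',\bar Y'')\to0$. Since $\bar Y$ is a convex combination of the two means, $\sigma_n^2\ge V_n-o(1)$.

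The variable $T-ET$ is the average of $c_i\varepsilon_i$ for bounded nonrandom weights $c_i$. This weighted array is regular for large $n$. Let $z'=\Phi^{-1}(1-\alpha/4)$. Applying Proposition 3.1 to both arrays gives, whatever the value of $ET$,
$$P\big(\sqrt n|T|\le\alpha\sigma_n/2\big)\le\alpha/2+o(1),\qquad P\big(\sqrt n|\bar Y-\bar\mu|>z'\sigma_n\big)\le\alpha/2+o(1).$$
Therefore $\bar Y\pm(2z'/\alpha)|T|$ is robust. For a homogeneous array $ET=0$, and the length is $O_P(n^{-1/2})$.

Now suppose that TC fails, and that $\sqrt n|\mathcal I_n|=O_P(1)$ under $\mathcal N(a_n\mathbf 1,I)$ for every sequence $a_n$. Fix $\eta\in(0,1/8)$. There is $L\ge2$ with
$$\limsup_n\ \sup_{a\in\mathbb R}\ P_{\mathcal N(a\mathbf 1,I)}\big(\sqrt n|\mathcal I_n|>L\big)\le\eta,\tag{A.7}$$
since otherwise a diagonal choice of $a_n$ would violate tightness.

Take $\kappa$ from Lemma A.4 for the parameters $(L,1/2,\eta)$. It does not depend on $\Delta$ or $\lambda$. Choose $\gamma\in(0,1/3)$ with $\sqrt{2\kappa\gamma}\le\eta$, and take the expanders of Lemma A.2(b).

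The law $Q_n$ is the mixture of $\mathcal N(\sqrt{2\kappa}\,\zeta u,I)$ over a standard normal $\zeta$. The component of $u$ orthogonal to $\mathbf 1$ has squared norm $1-m/n\le\gamma$. The total variation distance between $\mathcal N(x,I)$ and $\mathcal N(x',I)$ is at most $\|x-x'\|$. So $Q_n$ is within $\sqrt{2\kappa\gamma}$ of a mixture of the laws in (A.7), and
$$\limsup_n Q_n(\sqrt n|\mathcal I_n|>L)\le2\eta .$$
By Lemma A.4(a), the limiting coverage is at most $3\eta$ for some regular array. Since $\eta$ is arbitrary, $\mathcal I_n$ is not robust. ∎

**Proof of Theorem 3.3.** (a) Under SC, apply the interval of Theorem 3.1 to the summands (2.2). This gives the first property.

The first property implies the second. Consider the experiments in which each $y_i$ is a constant and $n^{-1}\sum_iy_i^2\ge1/4$. Every sequence of them is regular, has zero effects, and has $V_n\le1/(q(1-q))$. Fix $L>2z/\sqrt{q(1-q)}$. Choosing a nearly worst experiment for each $n$ shows that $P(\sqrt n|\mathcal I_n|>L)\to0$ uniformly over this class. Under $P_{n,0}$ the $y_i$ are i.i.d. uniform on $(0,1)$, so they belong to the class with probability tending to one.

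Finally, the second property implies SC. Use the identification (A.2) and repeat the proof that (c) implies (a) in Theorem 3.1, with part (b) of Lemma A.4.

(b) Under TC, apply the interval of Theorem 3.2 to (2.2). Under $P_{n,a_n}$ the summands are i.i.d. and bounded, so $ET^2=O(1/n)$. If TC fails, repeat the second half of the proof of Theorem 3.2, again with (A.2) and Lemma A.4(b). ∎

**Proof of Theorem 4.1.** By Assumption 4.1, the matrices in $\mathcal S_n$ have bounded absolute row sums, and hence bounded operator norms.

(a) Suppose that $v<V^*$. Along a subsequence, there are $\Sigma\in\mathcal S_n$ such that $E=(\Sigma-\Sigma^0)_+$ has bounded Frobenius norm and $n^{-1}\mathbf 1^\top\Sigma\mathbf 1\to v'>v$. Choose $t>0$ with $v'-1/t>v$. Put
$$b=n^{-1/2}\Sigma\mathbf 1,\qquad\Omega=\Sigma^0+E+t\,bb^\top .$$
Then $\|b\|=O(1)$ and $\Omega\succeq\Sigma$.

Let $Y=\mu+\varepsilon$, with independent $\mu\sim\mathcal N(0,\Omega-\Sigma)$ and $\varepsilon\sim\mathcal N(0,\Sigma)$. By Lemma A.3, the bound $|\mathcal I_n|\le2z\sqrt{v/n}$ still holds with probability tending to one. Given $Y$, the variable $\sqrt n\,\bar\mu$ is normal with variance
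$$n^{-1}\mathbf 1^\top\Sigma\mathbf 1-b^\top\Omega^{-1}b .$$
Since $\Omega\succeq t\,bb^\top$, we have $b^\top\Omega^{-1}b\le1/t$. Consequently,
$$\limsup_n P(\bar\mu\in\mathcal I_n)\le2\Phi\Big(z\sqrt{\frac{v}{v'-1/t}}\Big)-1<1-\alpha .$$
Fix values of $\mu$ whose coverage is at most this average. The resulting Gaussian array is regular and has covariance in $\mathcal S_n$, a contradiction.

(b) For $\delta>0$, let $\mathcal K=\{K\succeq0:\|K\|_F\le\delta n\}$. For symmetric $M$, the maximum of $\operatorname{tr}(KM)$ over $\mathcal K$ is $\delta n\|M_+\|_F$. The minimax theorem therefore gives
$$\beta_n(\delta):=\min_{K\in\mathcal K}\max_{\Sigma\in\mathcal S_n}\frac{\mathbf 1^\top\Sigma\mathbf 1-\operatorname{tr}(K(\Sigma-\Sigma^0))}n=\max_{\Sigma\in\mathcal S_n}\Big\{\frac{\mathbf 1^\top\Sigma\mathbf 1}n-\delta\|(\Sigma-\Sigma^0)_+\|_F\Big\}.\tag{A.8}$$
The last objective is nonnegative at $\Sigma^0$, and its first term is at most $C$. A maximizer thus satisfies $\|(\Sigma-\Sigma^0)_+\|_F\le C/\delta$. Hence $\limsup_n\beta_n(\delta)\le V^*$ for every $\delta$.

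Choose $\delta_n\to0$ so slowly that $\limsup_n\beta_n(\delta_n)\le V^*$. Let $K_n$ be a corresponding minimizer, so that $\|K_n\|_F=o(n)$, and put
$$\tilde V_n=\hat V_n(K_n)+\beta_n(\delta_n)-n^{-1}\operatorname{tr}(K_n\Sigma^0_n).$$
For every regular array with $\Sigma_n\in\mathcal S_n$, Proposition 3.2 and (A.8) give $\tilde V_n\ge V_n-o_P(1)$. By Proposition 3.1, the interval $\bar Y\pm z(\max(\tilde V_n,0)/n)^{1/2}$ is $\mathcal S$-robust. For a homogeneous regular array with covariance $\Sigma^0_n$, Proposition 3.2 gives $\tilde V_n=\beta_n(\delta_n)+o_P(1)$, which proves the length bound. ∎

**Proof of Theorem 4.2.** Let $T_r$ be the Chebyshev polynomial of degree $r$. Since $d/\rho=\cosh(\frac12\log(d-1))$, the claim is that $V^*=(1+T_r(d/\rho))/2$.

For the lower bound, take $\rho'\in(\rho,d)$ and set
$$g(x)=\frac{1+T_r(x/\rho')}2,\qquad\Sigma=g(A).$$
The entries of $\Sigma$ vanish beyond distance $r$. For large $n$, its eigenvalues on $\mathbf 1^\perp$ lie in $[0,1]$, and $\Sigma\mathbf 1=g(d)\mathbf 1$. Hence $\Sigma_{ii}\le1+g(d)/n$, so $\Sigma\in\mathcal S_n$. Also $\|(\Sigma-I)_+\|_F\le g(d)$. Thus $V^*\ge g(d)$. Let $\rho'\downarrow\rho$.

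For the upper bound, fix $R$ and take maximizers $\Sigma$ in (4.1) along a subsequence that attains the limit superior. Pass to a further subsequence on which
$$c_s=\lim_n n^{-1}\sum_{d_n(i,j)=s}\Sigma_{ij}$$
exists for $0\le s\le r$. Define polynomials by
$$\varphi_0=1,\qquad\varphi_1=x/d,\qquad x\varphi_s=\varphi_{s-1}+(d-1)\varphi_{s+1}\quad(s\ge1).$$
Then $\varphi_s(d)=1$. So $g=\sum_{s\le r}c_s\varphi_s$ has degree at most $r$ and satisfies $g(d)=\lim_n n^{-1}\mathbf 1^\top\Sigma\mathbf 1$.

On the infinite $d$-regular tree, $\varphi_s$ applied to the adjacency operator averages over the sphere of radius $s$. For a polynomial $f$, the entries of $f$ applied to this operator depend only on distance. At distance $s$ they therefore equal $\int f\varphi_s\,d\nu$. Here $\nu$ is the spectral measure of the tree at a node, whose support is $[-\rho,\rho]$ (McKay, 1981).

All but $o(n)$ neighborhoods of any fixed radius in $G_n$ are trees. Hence, for every real polynomial $h$,
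$$n^{-1}\operatorname{tr}\big(h(A)^2\Sigma\big)\to\int h^2g\,d\nu,\qquad n^{-1}\operatorname{tr}\big(h(A)^2\big)\to\int h^2\,d\nu .$$
On the other hand,
$$0\le\operatorname{tr}\big(h(A)^2\Sigma\big)\le\operatorname{tr}\big(h(A)^2\big)+R\|h(A)^2\|_F,$$
and the last term is $O(\sqrt n)$. Thus $0\le\int h^2g\,d\nu\le\int h^2\,d\nu$ for all $h$. By the Weierstrass theorem, $0\le g\le1$ on $[-\rho,\rho]$.

By Chebyshev's extremal theorem, a polynomial of degree at most $r$ that is bounded by one in absolute value on $[-1,1]$ is at most $T_r(x)$ at each $x>1$. Applied to $2g(\rho\,\cdot)-1$, this gives $2g(d)-1\le T_r(d/\rho)$. ∎

### A.3. Notation List

| Notation | Description | Place of definition |
|---|---|---|
| $N_n(i;s)$, $D(s)$ | neighborhood and its growth envelope | Section 2.1 |
| SC, TC | small-cluster and two-cluster conditions | Section 2.1 |
| $\Sigma_n$, $V_n$ | covariance of $Y_n$, variance of $\sqrt n\,\bar Y_n$ | Section 2.2 |
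| $\theta_s$ | dependence coefficients | Definition 2.1 |
| $\bar\tau_n$ | average treatment effect | Section 2.3.2 |
| $\hat V_n(K)$ | variance estimator with weight matrix $K$ | Section 3.1 |
| $P_{n,a}$ | benchmark experiment without interference | Section 3.4 |
| $V^*$ | efficiency bound | (4.1) |
| $u$, $\kappa$, $Q_n$ | direction, scale, and data law in the lower bounds | Lemma A.4 |
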